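\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\bk}{\mathbf k}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}
\title[Cercignani--Lampis boundary without smallness]{Boltzmann equation with Cercignani--Lampis boundary in convex domain: regularity and steady solutions without smallness}
\author{Claude}
\date{Autonomous unpublished manuscript}

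\begin{abstract}
We consider the hard-sphere Boltzmann equation in a bounded strictly convex domain with the Cercignani--Lampis (C-L) boundary condition. The wall temperature is an arbitrary positive Lipschitz function, and the accommodation coefficients take any values for which the scattering kernel is a function. We prove a weighted $C^1$ estimate for every steady solution with a Gaussian bound, and for every such dynamical solution with regular compatible data. The bound on the spatial gradient is uniform in time. We also construct steady solutions of every amplitude. Their mass can be prescribed when it is small, or when the wall temperature is nearly constant. In the latter case we prove uniqueness.
\end{abstract}

\maketitle

\section{Introduction}

The density $F(t,x,v)\ge0$ of a rarefied gas in a vessel $\Omega\subset\R^3$ obeys
\begin{equation}\label{BE}
\p_tF+v\cdot\nabla_xF=Q(F,F)=Q_+(F,F)-\nu_FF,
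\end{equation}
where
\[
Q_+(F,F)(v)=\iint_{\R^3\times\mathbb S^2}B\,F(u')F(v')\dd\omega\dd u,\qquad
\nu_F(v)=\iint_{\R^3\times\mathbb S^2}B\,F(u)\dd\omega\dd u,
\]
with $v'=v+[(u-v)\cdot\omega]\omega$ and $u'=u+v-v'$. We take the hard-sphere kernel $B=|v-u|\,q_0(\frac{v-u}{|v-u|}\cdot\omega)$, where $0\le q_0(s)\le C|s|$ and $q_0$ is not a.e.\ zero. Thus $\nu_F$ is a positive multiple of $\int|v-u|F(u)\dd u$.

Let $n=n(x)$ be the outer normal, $v_\perp=v\cdot n$, $v_\parallel=v-v_\perp n$, and $\gamma_\pm=\{(x,v)\in\p\Omega\times\R^3:\pm v_\perp>0\}$. The reflection law of Cercignani and Lampis \cite{CL} is
\begin{equation}\label{BC}
F=\cR F\ \text{ on }\gamma_-,\qquad \cR F(t,x,v):=\int_{\R^3}\kappa(x,v,u)F(t,x,u)\dd u,
\end{equation}
with
\begin{align*}
\kappa={}&\frac{(u_\perp)_+}{2\pi T_w^2r_\perp r_\parallel(2-r_\parallel)}\,
I_0\Big(\frac{\sqrt{1-r_\perp}\,v_\perp u_\perp}{T_wr_\perp}\Big)\\
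&\times\exp\Big(-\frac{v_\perp^2+(1-r_\perp)u_\perp^2}{2T_wr_\perp}-\frac{|v_\parallel-(1-r_\parallel)u_\parallel|^2}{2T_wr_\parallel(2-r_\parallel)}\Big)
\end{align*}
and $I_0(y)=\pi^{-1}\int_0^\pi e^{y\cos\phi}\dd\phi$. This formula defines $\cR F$ for all $v\in\R^3$. Our only assumption on the wall is that
\begin{equation}\label{wall}
T_w>0,\quad 0<r_\perp\le1,\quad 0<r_\parallel<2\quad\text{are Lipschitz functions on }\p\Omega .
\end{equation}
Put $T_M=\max T_w$ and $T_m=\min T_w$. Diffuse reflection is the case $r_\perp=r_\parallel=1$. Normalization and reciprocity of the kernel \cite{CL,C20} give
\begin{equation}\label{norm}
\int_{v_\perp<0}|v_\perp|\,\kappa\dd v=(u_\perp)_+,\qquad
\int_{\R^3}\kappa\, e^{-\frac{|u|^2}{2T_w}}\dd u=e^{-\frac{|v|^2}{2T_w}} .
\end{equation}

Weighted $C^1$ estimates in convex domains were introduced by Guo, Kim, Tonon and Trescases \cite{GKTT}. For diffuse reflection, Chen and Kim obtained such estimates for steady solutions \cite{CK22}, and later $W^{1,p}$ bounds for $p<3$ and decay of the gradient \cite{CK24}. Both papers work near a Maxwellian. For the C-L law, well-posedness is due to H.~Chen \cite{C20}; see also \cite{CKLi}. The work closest to ours is Chen's paper \cite{C21}, which treats constant accommodation coefficients. It gives a short-time weighted $C^1$ estimate under the condition
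\begin{equation}\label{oldT}
\frac{T_m}{T_M}>\max\Big(\frac{1-r_\parallel}{2-r_\parallel},\frac{\sqrt{1-r_\perp}-(1-r_\perp)}{r_\perp}\Big),
\end{equation}
and a steady estimate when $|T_w-T_0|$, $|1-r_\perp|$ and $|1-r_\parallel|$ are all small.

Steady solutions in bounded three-dimensional domains have been constructed by perturbation of a Maxwellian \cite{Gui,EGKM,DHWZ,CHK}, most recently for Maxwell's boundary condition \cite{Me}. Far from equilibrium, Arkeryd and Nouri found $L^1$ solutions in a slab \cite{AN00}, and in higher dimension with given inflow and a collision kernel truncated at small velocities \cite{AN02}. Bernou \cite{Be} treated the collisionless gas with a non-isothermal C-L wall. We know of no earlier construction of large steady solutions of \eqref{BE}--\eqref{BC} for an arbitrary wall temperature, even with diffuse reflection.

We assume that $\Omega=\{\xi<0\}$ is bounded and convex, where $\xi\in C^2(\R^3)$ and $\nabla^2\xi$ is positive definite on $\bar\Omega$. The kinetic distance of \cite{GKTT} is, up to constants,
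\[
\alpha=\min\{1,\tilde\alpha\},\qquad \tilde\alpha(x,v)=\sqrt{|v\cdot\nabla\xi(x)|^2-2\xi(x)\,v\cdot\nabla^2\xi(x)v}.
\]
We write $\lv=\sqrt{1+|v|^2}$ and
\[
\|F\|_{k,\theta}=\sup_{x,v}\,\lv^ke^{\theta|v|^2}|F|,\qquad \|F\|_\theta=\|F\|_{0,\theta}.
\]
Solutions are mild solutions (Definition \ref{def}). As in \cite{C21}, a weighted $C^1$ estimate is a weighted $L^\infty$ bound on first derivatives. We prove the corresponding Lipschitz bounds, so derivatives are understood a.e.

\subsection{Result for the dynamical equation}

\begin{theorem}\label{T1}
Assume \eqref{wall} and let $0<\theta<\vartheta<\frac1{2T_M}$.

\emph{(i)} For every $F_0\ge0$ with $\|F_0\|_\vartheta<\infty$ there is $t_0>0$ such that \eqref{BE}--\eqref{BC} has a solution on $[0,t_0]$ with $F(0)=F_0$ and $\|F(t)\|_{\vartheta-t}\le C\|F_0\|_\vartheta$. It is unique among solutions with a Gaussian bound.

\emph{(ii)} Let $F$ be any solution on $[0,\bar t]$ with $\sup_t\|F(t)\|_\vartheta\le A$. Suppose that for $v\ne0$ the datum $F_0$ is continuous up to $\p\Omega$, locally Lipschitz in the interior, and satisfies $F_0=\cR F_0$ on $\gamma_-$. Then for $0\le t\le\bar t$,
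\begin{align}
\|\alpha\nabla_xF(t)\|_\theta&\le C\big(A+\|\alpha\nabla_xF_0\|_\theta\big),\label{dx}\\
\|\alpha\nabla_vF(t)\|_\theta&\le Ce^{Ct}\big(A+\|\alpha\nabla_{x,v}F_0\|_\theta\big).\label{dv}
\end{align}
The constant $C$ depends on $\Omega,q_0,\theta,\vartheta,A$ and the wall, but not on $\bar t$.
\end{theorem}

\begin{remark}
The first theorem of \cite{C21} corresponds to $\theta=\frac1{4T_M}$. Theorem \ref{T1} removes \eqref{oldT}, and the estimates last as long as the Gaussian bound does. We do not claim that this bound persists for all time. The compatibility condition is not listed in \cite{C21}, but without it $F$ jumps along the characteristics that leave $\p\Omega$ at time zero.
\end{remark}

\subsection{Results for the steady equation}

We now consider
\begin{equation}\label{SBE}
v\cdot\nabla_xF=Q(F,F)\ \text{ in }\Omega\times\R^3,\qquad F=\cR F\ \text{ on }\gamma_- .
\end{equation}

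\begin{theorem}\label{T2}
Assume \eqref{wall} and let $0<\theta<\vartheta<\frac1{2T_M}$. Every solution of \eqref{SBE} with $\|F\|_\vartheta\le A$ satisfies
\[
\|\alpha\nabla_xF\|_\theta\le C,
\]
with $C$ depending only on $\Omega,q_0,\theta,\vartheta,A$ and the wall. In particular $\nabla_xF\in L^p(\Omega\times\R^3)$ for $1\le p<3$.
\end{theorem}

The next theorem provides such solutions. The mass of $F$ is $\iint_{\Omega\times\R^3}F$.

\begin{theorem}\label{T3}
Assume \eqref{wall}. There is $k_0$, depending only on the wall, such that the following holds for $k\ge k_0$. All solutions below are positive, are continuous for $v\neq0$, and have a Gaussian bound, so that Theorem \ref{T2} applies to them.

\emph{(i)} For every $A>0$, problem \eqref{SBE} has a solution with $\sup_{x,v}\lv^kF=A$.

\emph{(ii)} For every $\mathsf m>0$, either there is a solution of mass $\mathsf m$, or there are solutions of mass less than $\mathsf m$ with $\sup\lv^kF$ arbitrarily large. The first alternative holds for all small $\mathsf m$.

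\emph{(iii)} Fix $r_\perp,r_\parallel$ and $T_0,\mathsf m>0$. Let $\mu$ be the multiple of $e^{-|v|^2/2T_0}$ of mass $\mathsf m$, let $\frac1{4T_0}<\vartheta<\frac1{2T_0}$, and let $A>\|\mu\|_{4,\vartheta}$. There is $\delta>0$ such that, if $\|T_w-T_0\|_\infty\le\delta$, then exactly one solution has mass $\mathsf m$ and $\|F\|_{4,\vartheta}\le A$. For $0<\theta<\vartheta$ it satisfies
\[
\|F-\mu\|_{4,\vartheta}\le C\|T_w-T_0\|_{\infty},\qquad
\|\alpha\nabla_xF\|_\theta\le C'\|T_w-T_0\|_{W^{1,\infty}} .
\]
Only $C'$ depends on a bound for the Lipschitz constant of $T_w$.
\end{theorem}

\begin{remark}
Part (iii) extends the steady results of \cite{C20,C21} to all accommodation coefficients. Theorem \ref{T2} and part (i) contain no small parameter.
\end{remark}

\begin{remark}
One would like to prescribe an arbitrary mass for an arbitrary wall temperature. We do not prove this. By (ii), the only possible obstruction is blow-up of the amplitude at bounded mass. Our constants come from compactness arguments and are not explicit.
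\end{remark}

\subsection{Difficulty and proof strategy}

\textbf{The boundary.} Condition \eqref{oldT} arises in \cite{C20,C21} from following many reflections. We follow only one. After conjugation by any Gaussian weight with exponent in $(0,\frac1{2T_M})$, the C-L kernel is dominated by a kernel of diffuse type (Lemma \ref{Lker}).

\textbf{Regularity.} For a large solution, the differentiated collision term is not small. We use compactness in its place. If the estimate failed, suitably normalized difference quotients would converge weakly to zero. Velocity averaging \cite{GLPS} and the compactness of $Q_+$ then make their collision terms converge strongly. The change of variables from velocity to exit point used in \cite{CK22,C21} does the same for the boundary term. Differences are finite from the start, so no regularity is presupposed.

\textbf{Existence.} We have no a priori bound for \eqref{SBE}, so we impose one. We multiply the gain term and the inflow by a factor $\lambda\le1$ that keeps the solution in a prescribed ball, as in the proof of Schaefer's theorem. An artificial inflow of size $\e$ forces the fixed point onto the boundary of the ball. When $\e\to0$, conservation of mass gives $\lambda=1$. Related normalizations appear in the slab constructions of Arkeryd and Nouri \cite{AN00}. Compactness of iterates of the linearized steady problem is also used in \cite{CHK}.

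\subsection{Outline}
Section 2 collects the tools. Section 3 proves a difference estimate that covers both problems, and deduces Theorem \ref{T1}. Section 4 proves Theorems \ref{T2} and \ref{T3}.

\section{Preliminary}

\subsection{Basic setting}

We write $f\lesssim g$ for $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. For $x\in\bar\Omega$ and $v\ne0$, let
\[
\tb(x,v)=\max\{s\ge0:x-sv\in\bar\Omega\},\qquad \xb=x-\tb v .
\]
By strict convexity these functions are continuous. Also $\tb\lesssim|v|^{-1}$. We put $z=(t,x)$ and $V=(1,v)$.

\begin{definition}\label{def}
Let $I=[0,\bar t]$ and $\tau=\min\{t,\tb\}$, or let $I=\R$ and $\tau=\tb$. Put $\zeta=z-\tau V$. A solution on $I$ is a Borel function $F\ge0$ such that, for all $z\in I\times\bar\Omega$ and $v\neq0$,
\begin{equation}\label{mild}
F(z,v)=e^{-\int_0^\tau\nu_F(z-sV,v)\dd s}F(\zeta,v)+\int_0^\tau e^{-\int_0^s\nu_F(z-s'V,v)\dd s'}Q_+(F,F)(z-sV,v)\dd s .
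\end{equation}
Here $F(\zeta,v)$ is given by $F_0$ if $I=[0,\bar t]$ and $\tau=t$, and by $\cR F$ otherwise. A solution of \eqref{SBE} is a solution on $\R$ that does not depend on $t$.
\end{definition}

Let $\cH=L^2(\R^3,\lv^6\dd v)$. We use the following form of the averaging lemma.

\begin{lemma}[\cite{GLPS}]\label{Lav}
Let $\mathcal O\subset\R^4$ be open. If $g_j$ and $(\p_t+v\cdot\nabla_x)g_j$ are bounded in $L^2_{\rm loc}(\mathcal O\times\R^3)$, then $\int g_j\phi\dd v$ is precompact in $L^2_{\rm loc}(\mathcal O)$ for each $\phi\in C_c(\R^3)$.
\end{lemma}

Suppose in addition that $g_j(z,\cdot)$ is bounded in $\cH$, locally uniformly in $z$. A diagonal argument then gives a subsequence with $g_j(z,\cdot)\rightharpoonup g(z,\cdot)$ in $\cH$ for a.e.\ $z$, where $g$ is the distributional limit.

\subsection{Properties of the C-L kernel}

\begin{lemma}\label{Lker}
For $\gamma$ in a compact subset of $(0,\frac1{2T_M})$ there is $c_0>0$ such that
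\begin{equation}\label{ker}
e^{\gamma|v|^2}\kappa\, e^{-\gamma|u|^2}\lesssim(u_\perp)_+\,e^{-c_0(|u|^2+|v|^2)} .
\end{equation}
The same bound without the factor $(u_\perp)_+$ holds for $\nabla_{x,v,u}\kappa$, $\p_{T_w}\kappa$ and $\nabla_{x,v}\p_{T_w}\kappa$. There is also $c_1>0$ such that, uniformly in $0<\gamma\le\frac1{4T_M}$,
\begin{equation}\label{ker2}
e^{\gamma|v|^2}\kappa\, e^{-\gamma|u|^2}\lesssim|u|\,e^{-c_1(|v|-|u|)_+^2-c_1\gamma(|u|^2+|v|^2)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $a_\perp=\sqrt{1-r_\perp}$ and $a_\parallel=1-r_\parallel$. Both have modulus at most some $\bar a<1$. Put
\[
\mathsf q(v,u)=\frac{(|v_\perp|-a_\perp|u_\perp|)^2}{1-a_\perp^2}+\frac{|v_\parallel-a_\parallel u_\parallel|^2}{1-a_\parallel^2}.
\]
Since $I_0(y)\le e^{|y|}$, we have $\kappa\lesssim(u_\perp)_+e^{-\mathsf q(v,u)/2T_w}$. Expanding the squares gives $\mathsf q(v,u)-\mathsf q(u,v)=|v|^2-|u|^2$. Therefore
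\[
e^{\gamma|v|^2}\kappa\, e^{-\gamma|u|^2}\lesssim(u_\perp)_+\exp\Big(-\big(\tfrac1{2T_w}-\gamma\big)\mathsf q(v,u)-\gamma\,\mathsf q(u,v)\Big).
\]
Now \eqref{ker} and \eqref{ker2} follow from
\[
\mathsf q(v,u)+\mathsf q(u,v)\ge(1-\bar a)^2(|u|^2+|v|^2),\qquad \mathsf q(v,u)\ge(|v|-|u|)_+^2 .
\]
For the derivatives, write $I_0(y)=\Psi(y^2)$. The power series of $I_0$ shows that $0\le\Psi',\Psi''\le\Psi$ on $[0,\infty)$. Hence differentiating $\kappa/(u_\perp)_+$ once or twice in $u,v,n,T_w,r_\perp,r_\parallel$ costs only a polynomial in $|u|,|v|$. This is absorbed by decreasing $c_0$. The factor $(u_\perp)_+$ is Lipschitz.
\end{proof}

\subsection{Properties of the collision operator and the kinetic weight}

In the gain term write $u=v+s\omega+s'\omega'$, with $\omega'\perp\omega$ a unit vector. This gives Carleman's representation, which we take as the bilinear extension of $Q_+$:
\begin{equation}\label{carl}
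Q_+(G,H)(v)=\int_{\mathbb S^2}\int_{\mathbb S^2\cap\omega^\perp}\int_0^\infty\!\!\int_0^\infty \mathsf b(s,s')\,G(v+s\omega)H(v+s'\omega')\,ss'\dd s\dd s'\dd\omega'\dd\omega .
\end{equation}
The function $\mathsf b\ge0$ is bounded because $q_0(s)\le C|s|$. Symmetrizing $\mathsf b$ does not change $Q_+(F,F)$, so we assume $Q_+(G,H)=Q_+(H,G)$. If $\Pi_{u,v}$ is the plane through $v$ orthogonal to $u-v$, then
\begin{equation}\label{plane}
|Q_+(G,H)(v)|\lesssim\int_{\R^3}\frac{|G(u)|}{|u-v|}\Big(\int_{\Pi_{u,v}}|H|\Big)\dd u .
\end{equation}
Conservation of energy gives the usual bound
\begin{equation}\label{gauss}
|Q_+(G,H)|+|\nu_GH|\lesssim\lv e^{-\gamma|v|^2}\|G\|_\gamma\|H\|_\gamma\qquad(\gamma>0).
\end{equation}

Part (a) of the next lemma is Grad's estimate. Part (b) is a form of the compactness of the gain term due to Lions \cite{Li}.

\begin{lemma}\label{Lcol}
\emph{(a)} If $0<\gamma<\vartheta$ and $\|G\|_\vartheta\lesssim1$, then for some $c>0$
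\[
e^{\gamma|v|^2}\big(|Q_+(G,g)|+e^{-\vartheta|v|^2}|\nu_g|\big)\lesssim\int\bk(v,u)e^{\gamma|u|^2}|g(u)|\dd u,\qquad \bk(v,u)=\frac{e^{-c|v-u|^2}}{|v-u|}.
\]
\emph{(b)} For $G,H\in\cH$, the functions $Q_+(G,H)$ and $\nu_G$ are continuous. If $G_j\rightharpoonup G$ and $H_j\rightharpoonup H$ in $\cH$, then $Q_+(G_j,H_j)\to Q_+(G,H)$ and $\nu_{G_j}\to\nu_G$ locally uniformly.
\end{lemma}

\begin{proof}
(a) Let $u=v+s\omega$ and $y=v\cdot\omega$. The integral of $|G|$ over $\Pi_{u,v}$ is $O(e^{-\vartheta y^2})$. Moreover
\[
-\vartheta y^2+\gamma(|v|^2-|u|^2)=-\vartheta y^2-2\gamma sy-\gamma s^2\le-cs^2 .
\]
So \eqref{plane} bounds the first term. The second term has the kernel $|v-u|e^{-(\vartheta-\gamma)|v|^2-\gamma|u|^2}\lesssim\bk(v,u)$.

(b) Put $\tilde G_v(s,\omega)=s\langle s\rangle G(v+s\omega)\in L^2(\R_+\times\mathbb S^2)$. Then \eqref{carl} equals $\langle\tilde G_v,(\mathsf B\otimes\mathsf F)\tilde H_v\rangle$. Here $\mathsf B$ has the Hilbert--Schmidt kernel $\mathsf b(s,s')/\langle s\rangle\langle s'\rangle$, and $\mathsf F$ is integration over great circles. By the Funk--Hecke formula, the eigenvalues of $\mathsf F$ are $2\pi P_l(0)$, which tend to zero. Hence $\mathsf B\otimes\mathsf F$ is compact. If $v_j\to v$, then $(\tilde G_j)_{v_j}\rightharpoonup\tilde G_v$, and likewise for $H_j$. So $Q_+(G_j,H_j)(v_j)\to Q_+(G,H)(v)$. Finally, $G\mapsto\nu_G(v)$ is a bounded functional on $\cH$ that depends continuously on $v$.
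\end{proof}

Let $d=-\xi$. Let $\ell(x,v)$ be the length of the chord of $\bar\Omega$ through $x$ in the direction $v$, and set
\[
\fa(x,v)=|v|\,\ell(x,v)\lesssim|v| .
\]
This weight is constant along characteristics. The first comparison below is a version of the velocity lemma of \cite{G,GKTT}.

\begin{lemma}\label{Lgeo}
We have
\begin{gather}
\fa\sim\tilde\alpha\sim|v\cdot\nabla\xi(x)|+|v|\sqrt{d(x)}\sim|n(\xb)\cdot v|,\qquad
\int_0^{\tb}d(x-sv)^{-1/2}\dd s\lesssim\frac1{|v|},\label{g1}\\
\int\frac{\bk(v,u)}{\fa(x,u)}\dd u\lesssim d(x)^{-1/4}\lv^{-1/2}.\label{g2}
\end{gather}
If $x,x'\in\bar\Omega$ and $x_\rho=x+\rho(x'-x)$, then for $\rho_1,\rho_2\in[0,1]$
\begin{equation}\label{g3}
\int_0^1\frac{\dd\rho}{\fa(x_\rho,v)}\lesssim\frac1{\fa(x,v)},\qquad
|\tb(x_{\rho_1},v)-\tb(x_{\rho_2},v)|\lesssim\frac{|x-x'|}{\fa(x,v)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi(s)$, $0\le s\le\ell$, be the restriction of $d$ to the chord, parametrized by arclength. It vanishes at both ends and $-\varphi''\sim1$. Hence $\varphi\sim s(\ell-s)$, $\varphi'(0)\sim\ell$, and $d_*:=\max\varphi\sim\ell^2$. If the maximum is at $s_0$, then $d_*-\varphi(s)\sim(s-s_0)^2\sim\varphi'(s)^2$. This proves \eqref{g1}.

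For \eqref{g2}, cover $\R^3$ by unit balls and use the Cauchy--Schwarz inequality. It then suffices to show
\[
\int_{|u-v|\le1}\fa(x,u)^{-2}\dd u\lesssim d^{-1/2}\lv^{-1}.
\]
Away from $\p\Omega$ we have $\fa\sim|u|$, and this is clear. Near $\p\Omega$, let $u_1$ be the component of $u$ along $\nabla\xi$ and $\bar u$ the orthogonal component. Then $\fa^2\gtrsim u_1^2+d(|\bar u|^2+\mathbf 1_{|v|\ge2}|v|^2)$, and we integrate first in $u_1$.

Since $d$ is concave, $d_*(\cdot,v)$ is concave on $\bar\Omega$. So $\fa(x_\rho,v)\gtrsim\sqrt{1-\rho}\,\fa(x,v)$, which gives the first bound in \eqref{g3}. The second follows from $\nabla_x\tb=n(\xb)/(n(\xb)\cdot v)$ in $\Omega$.
\end{proof}

\subsection{Reparametrization of the characteristics}

\begin{lemma}\label{Lray}
Let $x_j\to x$ in $\bar\Omega$. Let $p_j(s,y,u)$, $s>0$, be Borel, continuous in $u$, and zero for $y\notin\Omega$. Suppose that $|p_j|\le C_Nd(y)^{-1/4}$ for $|u|\le N$, and that $p_j(s,y,\cdot)\to p(s,y,\cdot)$ locally uniformly for a.e.\ $(s,y)$. Then
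\[
\int_0^\infty|p_j(s,x_j-su,u)-p(s,x-su,u)|\dd s\to0\quad\text{in }L^2_{\rm loc}(\dd u).
\]
\end{lemma}

\begin{proof}
By \eqref{g1} the integral is locally $O(|u|^{-1})$. So it suffices to prove convergence in $L^1(\{N^{-1}\le|u|\le N\})$. On this set only $s\le CN$ contributes, and the part $s\le\delta$ is $O_N(\delta^{1/2})$ by \eqref{g1}. Substituting $y=x-su$, we bound the $L^1$ norm of the rest by
\[
\delta^{-3}\int_\delta^{CN}\!\!\int_{\R^3}\sup_{|u|\le N}|p_j(s,y+x_j-x,u)-p(s,y,u)|\dd y\dd s .
\]
This tends to zero by dominated convergence and the continuity of translations in $L^1$.
\end{proof}

The change of variables in the next lemma is that of \cite[Lemma 3]{CK22}.

\begin{lemma}\label{Lcov}
Let $x_*\in\bar\Omega$, and let $\phi\in C_c^1$ be supported in $\{u\ne0:\tb(x_*,u)>0\}$. For a Borel function $b$ on $\R\times\p\Omega\times\R^3$, the function
\[
(t,x)\mapsto\int\phi(u)\,b\big(t-\tb(x,u),\xb(x,u),u\big)\dd u
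\]
is Lipschitz for $t\in\R$ and $x\in\bar\Omega$ near $x_*$. Its Lipschitz constant is at most $C_\phi\sup(|b|+|\nabla_vb|)$.
\end{lemma}

\begin{proof}
Use $(t',y)=(t-\tb,\xb)$ as variables. The integral becomes
\[
\int_{\p\Omega}\int_{-\infty}^t\phi\Big(\frac{x-y}{t-t'}\Big)\,b\Big(t',y,\frac{x-y}{t-t'}\Big)\frac{|n(y)\cdot(x-y)|}{(t-t')^4}\dd t'\dd S_y .
\]
On the support of the integrand, $t-t'$ stays in a compact subset of $(0,\infty)$. So the integrand is Lipschitz in $(t,x)$, with the stated constant.
\end{proof}

\section{Weighted $C^1$-estimate of the dynamical solution}

In the following proposition $I$ is $[0,\bar t]$ or $\R$. In the first case $F_0$ is as in Theorem \ref{T1}(ii). In the second case all terms involving $F_0$ are omitted.

\begin{proposition}\label{P}
Let $0<\theta<\vartheta<\frac1{2T_M}$, and let $F$ be a solution on $I$ with $\sup_t\|F(t)\|_\vartheta\le A$. Let $\mu(v)$ be zero or a Maxwellian, with $\|\mu\|_\vartheta\le A$, and put
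\[
\Lambda=\sup_t\|F(t)-\mu\|_\vartheta+\|\cR\mu-\mu\|_\vartheta+\|\nabla_{x,v}(\cR\mu-\mu)\|_\vartheta+\|\alpha\nabla_xF_0\|_\theta .
\]
Then for all $z=(t,x)$ and $z'=(t',x')$ in $I\times\bar\Omega$,
\begin{align}
\alpha(x,v)\,|F(z',v)-F(z,v)|&\le C\Lambda|z-z'|,\label{P1}\\
\alpha(x,v)\,e^{\theta|v|^2}|F(t,x',v)-F(t,x,v)|&\le C\Lambda|x-x'|.\label{P2}
\end{align}
The constant depends only on $\Omega,q_0,\theta,\vartheta,A$ and uniform bounds for the wall data in \eqref{wall}.
\end{proposition}

\begin{proof}
We may assume $0<\Lambda<\infty$. Take $c_0$ from Lemma \ref{Lker} for $\gamma\in[\theta/2,\vartheta]$. Fix $\theta/2\le\theta_-<\theta<\theta_+<\vartheta$ with $\theta_+-\theta_-<c_0$. Put $b=\cR F$ and, for $r>0$,
\begin{align*}
M(r)&=\sup\{e^{\theta_-|v|^2}\fa(x,v)|F(z',v)-F(z,v)|:\ z,z'\in I\times\bar\Omega,\ |z-z'|\le r\},\\
M_\p(r)&=\sup\{e^{\theta_+|v|^2}|b(z',v)-b(z,v)|:\ z,z'\in I\times\p\Omega,\ |z-z'|\le r\}.
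\end{align*}
The Gaussian bound gives $M(r)\lesssim\Lambda$. The main task is to prove
\begin{equation}\label{goal}
M(r)\lesssim\Lambda r .
\end{equation}

\textbf{Step 1. The equation for differences.} Let $h\in\R^4$ with $|h|\le r$. Put $z'=z+h$, $F^h(z,v)=F(z',v)$ and $g=F^h-F$. Where $g$ is defined,
\begin{equation}\label{eqg}
(\p_t+v\cdot\nabla_x+\nu_F)g=Q_+(F+F^h,g)-F^h\nu_g .
\end{equation}
Set
\begin{equation}\label{defP}
P(z)=\sup_v\,e^{\theta_-|v|^2}\big(|Q_+(F+F^h,g)|+Ae^{-\vartheta|v|^2}|\nu_g|\big).
\end{equation}
By Lemma \ref{Lcol}(a) and \eqref{g2},
\begin{equation}\label{Pb}
\text{the expression under the supremum is }\lesssim M(r)\,d(x)^{-1/4}\lv^{-1/2}.
\end{equation}

Let $\tau,\zeta$ and $\tau',\zeta'$ be the exit data of $(z,v)$ and $(z',v)$. Write $\fa=\fa(x,v)$, and suppose $\fa>0$. By \eqref{g3},
\[
|\tau-\tau'|\lesssim r\lv/\fa,\qquad |\zeta-\zeta'|\lesssim r\lv^2/\fa .
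\]
Integrate \eqref{eqg} backward for the time $\tau_*=\min\{\tau,\tau'\}$. On the remaining piece of the longer characteristic use $|Q(F,F)|\lesssim\Lambda\lv e^{-\vartheta|v|^2}$, which follows from \eqref{gauss} and $Q(\mu,\mu)=0$. We obtain
\begin{equation}\label{rep}
|g(z,v)-E\Delta|\lesssim\Lambda r\lv^2e^{-\vartheta|v|^2}/\fa+e^{-\theta_-|v|^2}J,
\end{equation}
where
\[
E=e^{-\int_0^{\tau_*}\nu_F(z-sV,v)\dd s},\qquad \Delta=F(\zeta',v)-F(\zeta,v),\qquad J=\int_0^{\tau_*}P(z-sV)\dd s .
\]

Suppose that $\zeta$ and $\zeta'$ both lie in $I\times\p\Omega$. Join them in $I\times\p\Omega$ by a path of length $O(|\zeta-\zeta'|)$, and cut it into pieces of length at most $r$. This gives
\begin{equation}\label{lat}
|\Delta|\lesssim M_\p(r)\lv^2e^{-\theta_+|v|^2}/\fa .
\end{equation}
If both lie on $\{t=0\}$, integrate $\nabla_xF_0$ along the segment between them. By \eqref{g3} and the invariance of $\fa$,
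\begin{equation}\label{ini}
|\Delta|\lesssim\Lambda\big(|x-x'|+|v||t-t'|\big)e^{-\theta|v|^2}/\alpha(x,v).
\end{equation}
In the remaining case, some point of the segment $[z,z']$ satisfies $t=\tb$. At its exit point $F_0=b$ by compatibility. Splitting $\Delta$ there and using \eqref{g3}, we bound it by the sum of the right sides of \eqref{lat} and \eqref{ini}. Since $1/\alpha\lesssim\lv/\fa$, in all cases
\begin{equation}\label{main}
e^{\theta_-|v|^2}|g(z,v)|\lesssim\frac{M_\p(r)+\Lambda r}{\fa(x,v)}+J(z,v).
\end{equation}

On the boundary, write $b=\cR(F-\mu)+\cR\mu$ and use the Lipschitz bound for $\kappa$ in $x$. For $z,z'\in I\times\p\Omega$ this gives
\begin{equation}\label{bd}
e^{\theta_+|v|^2}|b(z',v)-b(z,v)|\le C\Lambda r+\Big|\int\psi(u)g(z,u)\dd u\Big|,\qquad\psi=e^{\theta_+|v|^2}\kappa(x,v,\cdot).
\end{equation}
By \eqref{ker} and $(u_\perp)_+\lesssim\fa(x,u)$,
\begin{equation}\label{dom}
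|\psi(u)g(z,u)|\lesssim M(r)e^{-c_0|u|^2}.
\end{equation}
In particular $M_\p(r)\lesssim\Lambda r+M(r)$.

Suppose now that \eqref{goal} fails. Then there are solutions $F_j$, with the same uniform bounds, and radii $r_j$ such that $M_j:=M(r_j)$ satisfies $M_j/(\Lambda_jr_j)\to\infty$. Since $M_j\lesssim\Lambda_j$, we have $r_j\to0$. In Steps 2--4 we pass to subsequences freely.

\textbf{Step 2. The collision term.} Take any $|h_j|\le r_j$ and any $z_j=(t_j,x_j)$ with $z_j,z_j+h_j\in I_j\times\bar\Omega$. We claim that
\begin{equation}\label{Jto0}
J_j(z_j,u)/M_j\lesssim|u|^{-1},\qquad J_j(z_j,\cdot)/M_j\to0\ \text{ in }L^2_{\rm loc}.
\end{equation}
The first bound follows from \eqref{Pb} and \eqref{g1}. For the second, we may assume $x_j\to x_*$ and $t_j\to t_*\in[0,\infty]$, with the convention $t_*=\infty$ if $I_j=\R$. Shift time so that $t_j$ becomes $0$.

On each compact subset of $\mathcal O=(-t_*,0)\times\Omega$, the function $g_j/M_j$ is defined for large $j$. It is $O(|v|^{-1}e^{-\theta_-|v|^2})$ there, so it is bounded in $\cH$. By \eqref{eqg} and \eqref{Pb}, its transport derivative is bounded in $L^2_{\rm loc}$. It tends to zero in distributions: moving the difference onto a test function gives the bound $O(\Lambda_jr_j/M_j)$.

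By Lemma \ref{Lav}, $g_j(z,\cdot)/M_j\rightharpoonup0$ in $\cH$ for a.e.\ $z\in\mathcal O$. Use Lemma \ref{Lcol}(b) for bounded $v$ and \eqref{Pb} for large $v$. We get $P_j/M_j\to0$ a.e.\ in $\mathcal O$. Extend $P_j$ by zero where it is not defined. Lemma \ref{Lray} then gives \eqref{Jto0}.

\textbf{Step 3. The boundary term.} We show that $M_\p(r_j)=o(M_j)$. Choose $z_j,h_j,v_j$ that attain at least half of $M_\p(r_j)$, and define $x_*,t_*$ as in Step 2. By Lemma \ref{Lker}, the functions $\psi_j$ in \eqref{bd} are locally equi-Lipschitz and locally bounded. So we may assume that they converge locally uniformly.

The set $\{n(x_*)\cdot u=0\}\cup\{\tb(x_*,u)=t_*,\ n(x_*)\cdot u>0\}$ is null. By \eqref{dom}, it is therefore enough to show that $g_j(z_j,\cdot)/M_j$ tends weakly to zero on compact subsets of
\[
U_1=\{u:n(x_*)\cdot u>0,\ \tb(x_*,u)>t_*\},\qquad U_2=\{u:n(x_*)\cdot u>0,\ \tb(x_*,u)<t_*\}.
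\]
On such compact sets $\fa(x_j,u)$ is bounded below. By \eqref{rep} and \eqref{Jto0}, we may replace $g_j$ by $E_j\Delta_j$.

On a compact subset of $U_1$, both characteristics reach the initial plane for large $j$. Then \eqref{ini} gives $\Delta_j=o(M_j)$.

On a compact subset of $U_2$, both characteristics reach the wall, and $\Delta_j/M_j$ is bounded by \eqref{lat}. Apply Lemma \ref{Lcov} to $b_j-\mu_j$, extended by zero outside $I_j$. This function and its $v$-gradient are $O(\Lambda_j)$. Hence $\Delta_j/M_j\to0$ in distributions, and so weakly-$*$ in $L^\infty$.

It remains to see that $E_j$ converges in $L^1$ on this set. Apply Lemmas \ref{Lav} and \ref{Lcol}(b) to the shifted $F_j$. They show that $\nu_{F_j}(z,\cdot)$ converges locally uniformly for a.e.\ $z\in\mathcal O$. Lemma \ref{Lray} then gives the convergence of $E_j$. Thus $E_j\Delta_j/M_j\rightharpoonup0$, as required.

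\textbf{Step 4. Proof of \eqref{goal}.} Let $P_j^*$ be the supremum of $d(x)^{1/4}P_j(z)$ over $|h|\le r_j$ and over all admissible $z$ with $x\in\Omega$. It is finite by \eqref{Pb}. Choose $h_j,z_j$ that attain at least half of it. Insert \eqref{main} into Lemma \ref{Lcol}(a) and use \eqref{g2}:
\[
P_j^*\lesssim M_\p(r_j)+\Lambda_jr_j+\sup_v\int\bk(v,u)J_j(z_j,u)\dd u .
\]
By \eqref{Jto0}, the part $|u|\le N$ of the integral is $o(M_j)$, and the part $|u|>N$ is $O(M_j/N)$. Together with Step 3, this gives $P_j^*=o(M_j)$.

By \eqref{g1}, $\fa J_j\lesssim P_j^*$ everywhere. So \eqref{main} yields
\[
M_j\lesssim M_\p(r_j)+\Lambda_jr_j+P_j^*=o(M_j),
\]
a contradiction. This proves \eqref{goal}, hence \eqref{P1} and $M_\p(r)\lesssim\Lambda r$.

\textbf{Step 5. The weight $e^{\theta|v|^2}$.} Let $h$ be purely spatial, $r=|h|$, and $M'=\sup e^{\theta|v|^2}\alpha|g|$. This is finite because $\theta<\vartheta$. By Lemma \ref{Lcol}(a) and \eqref{g2}, the right side of \eqref{eqg} is $O(M'd^{-1/4}e^{-\theta|v|^2})$. Repeat Step 1 with this bound, using \eqref{lat} and \eqref{ini} with $t=t'$. We get
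\[
e^{\theta|v|^2}\alpha|g|\le C\Lambda r+CM'/|v| .
\]
For $|v|\le2C$ use \eqref{goal} instead. Then $M'\le C'\Lambda r+M'/2$, which is \eqref{P2}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
\textbf{Local existence.} Let $t_0\le\min\{1,\vartheta/2\}$ and $\|F\|_*=\sup_{t\le t_0}\|F(t)\|_{\vartheta-t}$. Let $G$ be the mild solution of $(\p_t+v\cdot\nabla_x+a)G=q$, where $a\ge0$, with inflow $b$ and datum $G_0$. Since $\int_0^te^{-s|v|^2}\lv\dd s\lesssim\sqrt t$,
\[
e^{(\vartheta-t)|v|^2}|G|\le\|G_0\|_\vartheta+\mathbf 1_{\tb<t_0}\|b\|_*+C\sqrt{t_0}\,\|q/\lv\|_* .
\]
On $\gamma_+$, the condition $\tb(x,u)<t_0$ forces $u_\perp\lesssim t_0|u|^2$ by \eqref{g1}. Hence, by \eqref{ker}, the norm $[G]=\|G\|_*+4\|\cR G\|_*$ satisfies
\begin{equation}\label{lin}
[G]\le C\|G_0\|_\vartheta+(1+Ct_0)\|b\|_*+C\sqrt{t_0}\,\|q/\lv\|_* .
\end{equation}
For $F\ge0$, let $\Phi F$ be this solution with $(a,q,b,G_0)=(\nu_F,Q_+(F,F),\cR F,F_0)$. The difference $\Phi F-\Phi\tilde F$ has damping $\nu_F$, inflow $\cR(F-\tilde F)$, zero datum, and source
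\[
Q_+(F+\tilde F,F-\tilde F)-\nu_{F-\tilde F}\,\Phi\tilde F .
\]
Note that $\|\cR F\|_*\le[F]/4$. By \eqref{gauss} and \eqref{lin}, for small $t_0$ the map $\Phi$ is a contraction of $\{F\ge0:[F]\le2C\|F_0\|_\vartheta\}$. The same difference estimate, applied on successive short intervals, gives uniqueness.

\textbf{Derivatives in $x$.} Estimate \eqref{dx} is \eqref{P2} with $\mu=0$.

\textbf{Derivatives in $v$.} Let $\Lambda=A+\|\alpha\nabla_{x,v}F_0\|_\theta$. For $h\in\R^3$ with $|h|\le1$, now put $F^h(z,v)=F(z,v+h)$ and $g=F^h-F$. Set
\[
N(t)=\sup_{x\in\Omega,\,v}e^{\theta|v|^2}\alpha|g(t,x,v)|.
\]
For a fixed $\vartheta'\in(\theta,\vartheta)$ we have $\|F^h\|_{\vartheta'}\lesssim A$. So $N$ is bounded. The same fact gives $e^{\theta|v|^2}\alpha|g|\lesssim A|h|$ whenever $|h|\ge c\,\alpha(x,v)$ or $|h||v|\ge1$.

Suppose neither holds, with $c$ small. The function $\tilde\alpha$ is uniformly Lipschitz in $v$. Hence $\alpha(y,v+\rho h)\gtrsim\alpha(x,v)$ for $y$ on the chord and $0\le\rho\le1$. Also $n(\xb)\cdot(v+h)<0$ and $e^{\theta|v+\rho h|^2}\sim e^{\theta|v|^2}$. By the bound on $\nabla_v\kappa$, or on $\nabla_vF_0$,
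\[
|g(\zeta,v)|\lesssim\Lambda|h|e^{-\theta|v|^2}/\alpha(x,v).
\]
By \eqref{P1}, the function $s\mapsto F(z-sV,v+h)$ is Lipschitz on $[0,\tau]$, and $Q(F,F)(\cdot,v+h)$ is continuous in $I\times\Omega$. Compare this function, over a short time, with $F$ along the characteristic of velocity $v+h$. By \eqref{P2}, its derivative equals
\[
-Q(F,F)(z-sV,v+h)+O\big(\Lambda|h|e^{-\theta|v|^2}/\alpha(x,v)\big).
\]
Since $Q$ commutes with translations in $v$, the function $g$ satisfies \eqref{eqg} along the characteristic, up to this error. As in Step 5, we obtain
\[
N(t)\lesssim(1+t)\Lambda|h|+\sup_{x,v}\,\alpha(x,v)\int_0^\tau N(t-s)\,d(x-sv)^{-1/4}\dd s .
\]
By the Cauchy--Schwarz inequality and \eqref{g1},
\[
\alpha\int_0^{\tb}e^{-\lambda s}d(x-sv)^{-1/4}\dd s\lesssim\alpha\,(\lambda|v|)^{-1/2}\lesssim\lambda^{-1/2}.
\]
For a large fixed $\lambda$ we conclude that $\sup_te^{-\lambda t}N(t)\lesssim\Lambda|h|$. This is \eqref{dv}.
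\end{proof}

\section{Weighted $C^1$-estimate and existence for the steady equation}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Apply Proposition \ref{P} with $I=\R$ and $\mu=0$. For the last assertion, let $1<p<3$. By \eqref{g1}, $\int_{\mathbb S^2}\fa(x,\omega)^{-p}\dd\omega\lesssim d(x)^{(1-p)/2}$, which is integrable on $\Omega$. Since $|v|^{-p}$ is locally integrable, $e^{-\theta|v|^2}/\alpha\in L^p$. The case $p=1$ follows in the same way.
\end{proof}

\subsection{The solution map}

Fix $k\ge4$ and $0<\vartheta<\frac1{2T_M}$, and put
\[
W_\gamma(v)=\max\{1,|v|^{-5/4}\}\lv^{-k}e^{-\gamma|v|^2},\qquad W=W_\vartheta .
\]
Let $X$ be the Banach space of continuous functions on $\bar\Omega\times(\R^3\setminus\{0\})$ with $\|F\|_X=\sup|F|/W<\infty$. Let $X_+$ be its nonnegative cone. The singular factor leaves room for slow particles, for which we have no damping at first. Note that $W\in\cH$.

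\begin{lemma}\label{LQ}
If $0\le F\le\phi\, W_\gamma$ with $\gamma>0$, then for $|v|\ge2$
\begin{equation}\label{Qtail}
Q_+(F,F)(v)\le\frac{C_k\phi}{\gamma}\,W_\gamma(v)\int\frac{F(u)e^{\gamma|u|^2}}{|v-u|}\dd u .
\end{equation}
Moreover $Q_+(W,W)\lesssim\lv^{-k-1}e^{-\vartheta|v|^2}$ for all $v$.
\end{lemma}

\begin{proof}
In \eqref{carl} let $u=v+s\omega$ and $w=v+s'\omega'$. By symmetry we may restrict to $|u|\le|w|$, at the cost of a factor $2$. Since $|u|^2+|w|^2\ge|v|^2$, we then have
\[
|w|^2\ge e_0:=\max\{|v|^2-|u|^2,\ |v|^2/2\}.
\]
The integral of $W_\gamma$ over the part of any plane where $|w|^2\ge e_0$ is at most
\[
\pi\int_{e_0}^\infty(1+y)^{-k/2}e^{-\gamma y}\dd y\le C_k\gamma^{-1}W_\gamma(v)e^{\gamma|u|^2}.
\]
This gives \eqref{Qtail}. The last bound follows from \eqref{Qtail} for $|v|\ge2$, and from \eqref{plane} for $|v|\le2$.
\end{proof}

For $a\ge0$, the solution of $v\cdot\nabla_xG+aG=q$ with inflow $b$ is
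\[
\cS(a,q,b)(x,v)=e^{-\int_0^{\tb}a(x-sv,v)\dd s}\,b(\xb,v)+\int_0^{\tb}e^{-\int_0^sa(x-s'v,v)\dd s'}q(x-sv,v)\dd s .
\]
For $\sigma,\e\in[0,1]$ define, on $X_+$,
\[
\cT_{\sigma,\e}F=\cS\big(\sigma\nu_F,\ \sigma Q_+(F,F),\ \cR F+\e e^{-2\vartheta|v|^2}\big).
\]
Fixed points of $\cT_{1,0}$ are steady solutions. When $T_w\equiv T_0$ and $\mu$ is as in Theorem \ref{T3}(iii), we also use the linear map on $X$ given by
\[
\mathcal LH=\cS\big(\nu_\mu,\ 2Q_+(\mu,H)-\mu\nu_H,\ \cR H\big).
\]

We say that a bounded subset of $X$ has \emph{property} (P) if the following two conditions hold as $F$ ranges over it.
\begin{itemize}
\item For each $\phi\in C_c(\R^3)$, the functions $x\mapsto\int F\phi\dd v$ are equicontinuous at every point of $\Omega$.
\item For each $v$, the functions $x\mapsto\cR F(x,v)$ are equicontinuous on $\p\Omega$.
\end{itemize}
This property is preserved under multiplication by numbers in $[0,1]$ and under passage to the closed convex hull.

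\begin{lemma}\label{Lcomp}
Let $\cT$ be $\cT_{\sigma,\e}$ or $\mathcal L$.

\emph{(a)} $\cT$ is bounded and uniformly continuous on bounded sets. The map $\cT_{\sigma,\e}$ depends continuously on $\sigma$, $\e$ and $T_w\in C(\p\Omega)$, uniformly on bounded sets.

\emph{(b)} $\cT$ maps sets with property \emph{(P)} to precompact sets.

\emph{(c)} If $F$ ranges over a bounded set on which $v\cdot\nabla_xF$ is bounded in $L^2_{\rm loc}$, then the functions $\cT F$ have property \emph{(P)}.

\emph{(d)} If $F_j$ is bounded, $\lambda_j\in[0,1]$, and $F_j-\lambda_j\cT F_j\to0$, then $F_j$ is precompact.
\end{lemma}

\begin{proof}
Write $\cT F=\cS(a,q,b)$. The data $a,q,b$ are continuous by Lemmas \ref{Lker} and \ref{Lcol}(b), so $\cT F$ is continuous. On bounded sets, Lemmas \ref{Lker} and \ref{LQ} give
\[
a\lesssim\lv,\qquad |q|\lesssim\lv^{-k-1}e^{-\vartheta|v|^2},\qquad |b|+|\nabla_vb|\lesssim e^{-(\vartheta+c)|v|^2}.
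\]
Since $\tb\lesssim|v|^{-1}$, it follows that
\begin{equation}\label{gain}
|\cT F|\lesssim\min\{|v|^{1/4},|v|^{-2}\}\,W .
\end{equation}
So, for images of a bounded set, convergence in $X$ is equivalent to uniform convergence on each set $\bar\Omega\times\{N^{-1}\le|v|\le N\}$. On these sets the data are Lipschitz in $F$ and in the parameters. This proves (a).

(b) Let $F_j$ have property (P). By the Arzel\`a--Ascoli theorem we may assume that $b_j$ converges locally uniformly, and that all velocity averages converge locally uniformly in $\Omega$. By Lemma \ref{Lcol}(b), $a_j$ and $q_j$ then converge locally uniformly in $\Omega\times\R^3$. By \eqref{g1}, a characteristic spends time $O(\delta^{1/2}/|v|)$ in $\{d<\delta\}$. Hence $\cT F_j$ converges uniformly for $N^{-1}\le|v|\le N$, and so in $X$.

(c) Let $G_j=\cT F_j$, and let $x_j,x_j'\to x$ in $\bar\Omega$. It suffices to show that, along a subsequence, $G_j(x_j,\cdot)-G_j(x_j',\cdot)$ tends to zero in distributions on
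\[
U=\{u\neq0:\tb(x,u)>0\}.
\]
Indeed, these functions are dominated by $CW$. The set $U$ is $\R^3\setminus\{0\}$ if $x\in\Omega$, and is the outgoing half-space if $x\in\p\Omega$.

By Lemmas \ref{Lav} and \ref{Lcol}(b), we may assume that $a_j(y,\cdot)$ and $q_j(y,\cdot)$ converge locally uniformly for a.e.\ $y\in\Omega$. By Lemma \ref{Lray}, the functions $\cS(a_j,q_j,0)$ evaluated at $x_j$ and at $x_j'$ converge in $L^1_{\rm loc}(U)$ to the same limit. The same holds for the factors $e^{-\int_0^{\tb}a_j}$. Finally,
\[
b_j(\xb(x_j,u),u)-b_j(\xb(x_j',u),u)
\]
is bounded and tends to zero in distributions on $U$, by Lemma \ref{Lcov}. This proves (c).

(d) By (a), $F_j-(\lambda_j\cT)^3F_j\to0$. The transport derivative of $\lambda_j\cT F_j$ is $O(\lv W)$. So $(\lambda_j\cT)^2F_j$ has property (P) by (c), and $(\lambda_j\cT)^3F_j$ is precompact by (b).
\end{proof}

\begin{lemma}\label{Lsol}
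\emph{(a)} If $0\ne F\in X_+$ and $F=\cT_{\sigma,0}F$, then $F>0$ and $\nu_F\gtrsim\lv$. If $\sigma=1$, then also $\|F\|_{k,\vartheta}<\infty$.

\emph{(b)} Let $F_j$ be steady solutions, bounded in $X$, whose wall temperatures converge uniformly to $T_w$. Then a subsequence converges in $\|\cdot\|_{k,\vartheta}$ to a steady solution for $T_w$.
\end{lemma}

\begin{proof}
(a) Follow a characteristic forward from an interior point where $F>0$. It reaches a point $y\in\p\Omega$ with $\cR F(y,\cdot)>0$. Every other boundary point $y'$ is joined to $y$ by a chord, so $F(y',y'-y)>0$ and $\cR F(y',\cdot)>0$. Hence $F>0$, and $\nu_F\gtrsim\lv$ by continuity. For $\sigma=1$ we get
\begin{equation}\label{slow}
F(x,v)\le\sup_y\cR F(y,v)+\frac{\sup_yQ_+(F,F)(y,v)}{\inf_y\nu_F(y,v)} ,
\end{equation}
so $F$ is bounded near $v=0$.

(b) By Lemma \ref{Lcomp}(a) and (d), a subsequence converges in $X$ to a steady solution $F$. It remains to prove uniform convergence for $|v|\le1$.

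If $F\neq0$, then $\nu_{F_j}$ is bounded below for large $j$. The difference $F_j-F$ has damping $\nu_{F_j}$. Its inflow and its source $Q_+(F_j+F,F_j-F)-\nu_{F_j-F}F$ tend to zero uniformly for $|v|\le1$. So $F_j\to F$ uniformly there.

If $F=0$, we may assume $\sigma_j=\|F_j\|_X\in(0,1]$. Then $H_j=F_j/\sigma_j$ is a fixed point of $\cT_{\sigma_j,0}$, for the $j$-th wall. By Lemma \ref{Lcomp}, a subsequence converges to some $H=\cT_{0,0}H$ with $\|H\|_X=1$. By (a), $\nu_{F_j}=\sigma_j\nu_{H_j}\gtrsim\sigma_j$ for large $j$. Now \eqref{slow} gives $F_j\lesssim\sigma_j\to0$.
\end{proof}

\subsection{Steady solutions of prescribed norm}

\begin{proposition}\label{Pex}
For every norm $\cN$ on $X$ equivalent to $\|\cdot\|_X$, there is a steady solution $F\in X_+$ with $\cN(F)=1$.
\end{proposition}

\begin{proof}
For $0<\e\le1$ let
\[
\Phi F=\lambda(F)\,\cT_{1,\e}F,\qquad\lambda(F)=\frac1{\max\{1,\cN(\cT_{1,\e}F)\}} .
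\]
This map is continuous on $X_+$, and $\cN(\Phi F)\le1$. If $\cN(F)\le1$, then
\[
|v\cdot\nabla_x\Phi F|\le Q_+(F,F)+\nu_F\,\Phi F\le C_0\lv W,
\]
where $C_0$ depends only on the constants in the equivalence of the norms. So $\Phi$ preserves the closed convex set
\[
\mathcal C_0=\{F\in X_+:\ \cN(F)\le1,\ |v\cdot\nabla_xF|\le C_0\lv W\text{ in distributions}\}.
\]
Let $\mathcal C_1\subset\mathcal C_0$ be the closed convex hull of $\Phi(\mathcal C_0)$. It is preserved by $\Phi$, and it has property (P) by Lemma \ref{Lcomp}(c). Thus $\Phi(\mathcal C_1)$ is precompact by Lemma \ref{Lcomp}(b). Schauder's theorem gives a fixed point $F_\e$. With $\lambda_\e=\lambda(F_\e)\in(0,1]$, it satisfies
\[
v\cdot\nabla_xF_\e+\nu_{F_\e}F_\e=\lambda_\e Q_+(F_\e,F_\e),\qquad F_\e|_{\gamma_-}=\lambda_\e\big(\cR F_\e+\e e^{-2\vartheta|v|^2}\big).
\]
Integrate over $\Omega\times\R^3$. Using $\int Q_+(F,F)\dd v=\int\nu_FF\dd v$ and the first identity in \eqref{norm}, we find
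\begin{equation}\label{mass}
(1-\lambda_\e)\Big(\int_{\gamma_+}F_\e\,v_\perp+\iint\nu_{F_\e}F_\e\Big)=\lambda_\e\,\e\int_{\gamma_-}e^{-2\vartheta|v|^2}|v_\perp|>0 .
\end{equation}
Therefore $\lambda_\e<1$, and this means that $\cN(F_\e)=1$.

By Lemma \ref{Lcomp}(a) and (d), along a sequence $\e\to0$ we have $F_\e\to F$ in $X$ and $\lambda_\e\to\lambda$. Then $\cN(F)=1$ and $F=\lambda\cT_{1,0}F$. Since $F\ne0$, we have $\iint\nu_FF>0$. Passing to the limit in \eqref{mass} gives $\lambda=1$.
\end{proof}

A large norm in $X$ could be due to the Gaussian weight alone. The next lemma shows that a polynomial bound controls the Gaussian tail. Let $p_0=3/c_1$, with $c_1$ from \eqref{ker2}, and let $k_0=2p_0+4$.

\begin{lemma}\label{Ltail}
Let $k\ge k_0$ and $A>0$. There is $\vartheta_A\in(0,\frac1{4T_M}]$ such that, if $\vartheta\le\vartheta_A$, every steady solution $F\in X_+$ with $F\le AW_0$ satisfies $\|F\|_X\le A\vartheta^{-p_0}$.
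\end{lemma}

\begin{proof}
For $0<\gamma\le\vartheta$ put $\phi=\phi(\gamma)=\sup F/W_\gamma$. This function is finite, nondecreasing, convex and lower semicontinuous on $(0,\vartheta]$, hence continuous. Also $\gamma^{p_0}\phi(\gamma)\to0$ as $\gamma\to0$. So it suffices to prove that
\[
\phi(\gamma)\le2A\gamma^{-p_0}\quad\Longrightarrow\quad\phi(\gamma)\le A\gamma^{-p_0}.
\]

If $\gamma|v|^2\le p_0\log(1/\gamma)$, then $F/W_\gamma\le A\gamma^{-p_0}$ by hypothesis. Now let $\gamma|v|^2>p_0\log(1/\gamma)$, so that $|v|\ge2$ if $\vartheta_A$ is small. We have $\lv^k\langle u\rangle^{-k}e^{-c_1(|v|-|u|)_+^2}\le C_k$. So \eqref{ker2} gives
\[
\cR F\le C\phi\,\gamma^{-2}e^{-c_1\gamma|v|^2}W_\gamma\le C\phi\,\gamma\,W_\gamma .
\]
In \eqref{Qtail} we split the integral at $|u|^2=1/\gamma$. For $|u|^2\le1/\gamma$ we have $Fe^{\gamma|u|^2}\le eAW_0$. For $|u|^2>1/\gamma$,
\[
Fe^{\gamma|u|^2}\le\phi\langle u\rangle^{-k}\le\phi\,\gamma^{(k-4)/2}\langle u\rangle^{-4}\le2A\langle u\rangle^{-4}.
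\]
The integral in \eqref{Qtail} is therefore $O(A/|v|)$. Since $\tb\lesssim|v|^{-1}$,
\[
\frac{F}{W_\gamma}\le C\phi\Big(\gamma+\frac{A}{\gamma|v|^2}\Big)\le C\phi\Big(\gamma+\frac A{p_0\log(1/\gamma)}\Big)\le\frac\phi2,
\]
provided that $\vartheta_A$ is small. Thus $\phi\le\max\{A\gamma^{-p_0},\phi/2\}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}(i), (ii)}]
Take $\vartheta=\vartheta_A$. For $0<\eta\le1$ let
\[
W^\eta=\max\{1,(\eta/|v|)^{5/4}\}\lv^{-k}\le W_0,\qquad
\cN_\eta(F)=\max\Big\{\frac{\sup|F|/W^\eta}{A},\ \frac{\|F\|_X}{2A\vartheta^{-p_0}}\Big\}.
\]
Proposition \ref{Pex} gives a steady solution $F_\eta$ with $\cN_\eta(F_\eta)=1$. By Lemma \ref{Ltail}, the second entry of the maximum is at most $1/2$. So $\sup F_\eta/W^\eta=A$. By Lemma \ref{Lsol}(b), along a sequence $\eta\to0$ the $F_\eta$ converge in $\|\cdot\|_{k,\vartheta}$ to a steady solution $F$. Hence
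\[
\sup\lv^kF=\lim_{\eta\to0}\,\sup F/W^\eta=A .
\]
With Lemma \ref{Lsol}(a), this proves (i).

For (ii), use the norm $\max\{\cN_1(F),\|F\|_{L^1}/\mathsf m\}$. The resulting solution either has mass $\mathsf m$, or has smaller mass and $\sup\lv^kF\ge\sup F/W_0=A$. Since $A$ is arbitrary, the dichotomy follows. Now fix $A=1$. The steady solutions with $\cN_1(F)=1$ form a compact set that does not contain $0$, so their masses have a positive lower bound. Every $\mathsf m$ below that bound is attained.
\end{proof}

\subsection{Nearly constant wall temperature}

From now on $k=4$, and $\mu,\vartheta$ are as in Theorem \ref{T3}(iii).

\begin{lemma}\label{LH}
Let $T_w\equiv T_0$. If $F\in X_+$ is a steady solution, or if $F\in X$ and $F=\mathcal LF$, then $F$ is a constant multiple of $\mu$.
\end{lemma}

\begin{proof}
Let $f=F/\mu$. Take $\Psi(s)=s\log s$ in the first case, where we may assume $F\neq0$, and $\Psi(s)=s^2$ in the second. All integrals below converge absolutely. In the first case this holds because the inflow term in \eqref{mild} gives $F\gtrsim e^{-C|v|^2-C/|v|}$. In the second case it holds because $\vartheta>\frac1{4T_0}$.

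By \eqref{norm}, $\kappa(x,v,u)\mu(u)\dd u/\mu(v)$ is a probability measure with positive density on $\{u_\perp>0\}$. Jensen's inequality and \eqref{norm} give the Darroz\`es--Guiraud inequality (see \cite{CIP}):
\[
\int_{\gamma_+}\Psi(f)\mu\,v_\perp-\int_{\gamma_-}\Psi(f)\mu\,|v_\perp|\ge0 .
\]
Equality forces $f(x,\cdot)$ to be constant for each $x\in\p\Omega$.

By Green's formula, the left side equals $\iint\Psi'(f)\,v\cdot\nabla_xF$. Here $v\cdot\nabla_xF$ is the nonlinear or the linearized collision term. By the $H$-theorem or its linearized form \cite{CIP}, this integral is nonpositive, and it vanishes only if that collision term vanishes. So equality holds in both places. Thus $f$ is constant along chords and independent of $v$ on $\p\Omega$. Any two boundary points are joined by a chord, so $f$ is constant.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}(iii)}]
By Lemmas \ref{Lsol}(b) and \ref{LH}, as $\delta\to0$ every steady solution with $\|F\|_X\le A$ is within $o(1)$ of a multiple of $\mu$ in $\|\cdot\|_{4,\vartheta}$. Apply Proposition \ref{Pex} with
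\[
\cN(F)=\max\{\|F\|_X/A,\ \|F\|_{L^1}/\mathsf m\}.
\]
The solution has mass at most $\mathsf m$, so the multiple is at most $1+o(1)$. For small $\delta$ this gives $\|F\|_X\le\|F\|_{4,\vartheta}<A$. Hence the mass equals $\mathsf m$.

Next let $F,G$ be solutions of mass $\mathsf m$ and norm at most $A$, for wall temperatures $T_w,\tilde T_w$ within $\delta$ of $T_0$. We claim that, for small $\delta$,
\begin{equation}\label{stab}
\|F-G\|_X\le C\|T_w-\tilde T_w\|_\infty .
\end{equation}
Otherwise there are such pairs $F_j\ne G_j$ with $\delta_j\to0$ and $\|T_{w,j}-\tilde T_{w,j}\|_\infty=o(\|F_j-G_j\|_X)$. Both $F_j$ and $G_j$ tend to $\mu$ in $\|\cdot\|_{4,\vartheta}$. The function $H_j=(F_j-G_j)/\|F_j-G_j\|_X$ solves
\[
(v\cdot\nabla_x+\nu_\mu)H_j=2Q_+(\mu,H_j)-\mu\nu_{H_j}+e_j,
\]
where
\[
e_j=Q_+(F_j+G_j-2\mu,H_j)-\nu_{F_j-\mu}H_j-(G_j-\mu)\nu_{H_j}=o(1)\lv W .
\]
By the bound on $\p_{T_w}\kappa$, its inflow is the reflection of $H_j$ at temperature $T_0$, up to an error $o(1)W$. Since $\nu_\mu\gtrsim\lv$, we get $H_j-\mathcal LH_j\to0$ in $X$. By Lemma \ref{Lcomp}(d), a subsequence converges to some $H=\mathcal LH$ with $\|H\|_X=1$ and zero mass. This contradicts Lemma \ref{LH} and proves \eqref{stab}.

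Taking $\tilde T_w=T_w$ in \eqref{stab} gives uniqueness. Taking $\tilde T_w=T_0$ and $G=\mu$ gives $\|F-\mu\|_X\lesssim\|T_w-T_0\|_\infty$. For $|v|\le1$, the function $F-\mu$ has damping $\nu_F\gtrsim1$, while its source and its inflow are $O(\|T_w-T_0\|_\infty)$. So the same bound holds in $\|\cdot\|_{4,\vartheta}$.

Finally, by \eqref{norm},
\[
\cR\mu-\mu=(T_w-T_0)\int_0^1\!\!\int\p_{T_w}\kappa\big|_{T_0+\rho(T_w-T_0)}\,\mu(u)\dd u\dd\rho .
\]
By Lemma \ref{Lker}, the quantity $\Lambda$ in Proposition \ref{P} is $O(\|T_w-T_0\|_{W^{1,\infty}})$. The gradient estimate is now \eqref{P2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN00} L. Arkeryd and A. Nouri, \emph{$L^1$ solutions to the stationary Boltzmann equation in a slab}, Ann. Fac. Sci. Toulouse Math. (6) 9 (2000), 375--413.

\bibitem{AN02} L. Arkeryd and A. Nouri, \emph{The stationary Boltzmann equation in $\R^n$ with given indata}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002), 359--385.

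\bibitem{Be} A. Bernou, \emph{Convergence toward the steady state of a collisionless gas with Cercignani--Lampis boundary condition}, Comm. Partial Differential Equations 47 (2022).

\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CL} C. Cercignani and M. Lampis, \emph{Kinetic models for gas-surface interactions}, Transport Theory Statist. Phys. 1 (1971), 101--114.

\bibitem{C20} H. Chen, \emph{Cercignani--Lampis boundary in the Boltzmann theory}, Kinet. Relat. Models 13 (2020).

\bibitem{C21} H. Chen, \emph{Regularity of Boltzmann equation with Cercignani--Lampis boundary in convex domain}, arXiv:2105.10052.

\bibitem{CK22} H. Chen and C. Kim, \emph{Regularity of stationary Boltzmann equation in convex domains}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{CK24} H. Chen and C. Kim, \emph{Gradient decay in the Boltzmann theory of non-isothermal boundary}, Arch. Ration. Mech. Anal. 248 (2024).

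\bibitem{CKLi} H. Chen, C. Kim and Q. Li, \emph{Local well-posedness of Vlasov--Poisson--Boltzmann equation with generalized diffuse boundary condition}, J. Stat. Phys. 179 (2020).

\bibitem{CHK} I-K. Chen, C.-H. Hsia and D. Kawagoe, \emph{On the existence and regularity of weakly nonlinear stationary Boltzmann equations: a Fredholm alternative approach}, arXiv:2501.02419.

\bibitem{DHWZ} R. Duan, F. Huang, Y. Wang and Z. Zhang, \emph{Effects of soft interaction and non-isothermal boundary upon long-time dynamics of rarefied gas}, arXiv:1807.05700.

\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, \emph{Non-isothermal boundary in the Boltzmann theory and Fourier law}, Comm. Math. Phys. 323 (2013), 177--239.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.

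\bibitem{Gui} J.-P. Guiraud, \emph{Probl\`eme aux limites int\'erieur pour l'\'equation de Boltzmann en r\'egime stationnaire, faiblement non lin\'eaire}, J. M\'ecanique 11 (1972).

\bibitem{G} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010), 713--809.

\bibitem{GKTT} Y. Guo, C. Kim, D. Tonon and A. Trescases, \emph{Regularity of the Boltzmann equation in convex domains}, Invent. Math. 207 (2017), 115--290.

\bibitem{Li} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications I, II}, J. Math. Kyoto Univ. 34 (1994).

\bibitem{Me} R. Medina, \emph{The Boltzmann equation with non-isothermal Maxwell boundary conditions}, arXiv:2604.13572.

\end{thebibliography}

\end{document}
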